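\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}

\title{Partial resolution preserving the Gorenstein index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex variety has a projective birational modification with rational Gorenstein singularities that is an isomorphism over the rational Gorenstein locus. More generally, partial resolution and locally stable reduction can be carried out without changing given klt singularities and without raising the Cartier index of the canonical divisor. For log canonical singularities, such partial resolutions need not exist.
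\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

All varieties in this paper are defined over $\mathbb{C}$. We study partial resolutions whose singularities belong to the following class.

\begin{defn}[$r$-Gorenstein klt variety]\label{defn--rgor}
Let $r$ be a positive integer. A normal variety $X$ is \emph{$r$-Gorenstein klt} if $rK_X$ is Cartier and $(X,0)$ is klt.
\end{defn}

For $r=1$ these are exactly the varieties with rational Gorenstein singularities \cite[Corollary 5.24]{km}. Our main result says that all other singularities can be removed while these are left untouched.

\begin{thm}[Partial resolution]\label{thm--main}
Let $X$ be a variety and let $U\subset X$ be a non-empty $r$-Gorenstein klt open subset. Then there is a projective birational morphism $f\colon Y\to X$ such that
\begin{enumerate}[label=(\roman*)]
\item $f$ is an isomorphism over $U$, and
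\item $Y$ is $r$-Gorenstein klt.
\end{enumerate}
In particular, every variety with rational Gorenstein singularities has a compactification with rational Gorenstein singularities, which can be taken projective if the variety is quasi-projective.
\end{thm}

We deduce this from a logarithmic version, in which a boundary divisor is allowed.

\begin{thm}[Dlt extension]\label{thm--dlt}
Let $X$ be a variety, let $U\subset X$ be a non-empty open subset, and let $(U,\Delta)$ be a klt pair such that $r(K_U+\Delta)$ is Cartier. Then there is a projective birational morphism $f\colon Y\to X$ from a normal variety such that
\begin{enumerate}[label=(\roman*)]
\item $f$ is an isomorphism over $U$, and $D:=Y\setminus U$ is the support of an effective Cartier divisor,
\item $(Y,\Delta_Y+D)$ is dlt, where $\Delta_Y$ is the closure of $\Delta$ and $D$ is reduced, and
\item $r(K_Y+\Delta_Y+D)$ is Cartier.
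\end{enumerate}
\end{thm}

The method also applies to families over a base of any dimension. Locally stable morphisms are recalled in Definition \ref{defn--locst}.

\begin{thm}[Locally stable reduction]\label{thm--reduction}
Let $X\to S$ be a projective surjective morphism of quasi-projective varieties whose generic fiber $X_\eta$ is geometrically integral. Suppose that $(X_\eta,\Delta_\eta)$ is a klt pair and $r(K_{X_\eta}+\Delta_\eta)$ is Cartier. Then there are a projective alteration $S'\to S$ with $S'$ smooth, a klt pair $(Y,\Gamma)$, and a projective morphism $Y\to X\times_SS'$ such that
\begin{enumerate}[label=(\roman*)]
\item over the generic point of $S'$, this morphism identifies $(Y,\Gamma)$ with the base change of $(X_\eta,\Delta_\eta)$,
\item $(Y,\Gamma)\to S'$ is locally stable, and
\item $r(K_Y+\Gamma)$ is Cartier.
\end{enumerate}
In particular, if $r=1$, then $Y\to S'$ is flat and all its fibers are Gorenstein and semi-log canonical.
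\end{thm}

\begin{rem}[Log canonical singularities]\label{rem--lc}
The klt assumption in Theorems \ref{thm--main} and \ref{thm--dlt} cannot be weakened to log canonicity, even if we only ask for a log canonical model. We show in Theorem \ref{thm--lc} that the fourfold
\begin{equation}\label{eq--example}
U=\{tw^2=x^5y+t^2y^5z+t^3z^5x,\ t\neq 0\}\subset \mathbb{A}^5
\end{equation}
is Gorenstein and log canonical, but has no Gorenstein log canonical compactification.
\end{rem}

For any class of singularities, one can ask for a modification that belongs to the class and is an isomorphism wherever the original variety does. For smoothness this is Hironaka's theorem, and for the Cohen--Macaulay property it is a theorem of \v{C}esnavi\v{c}ius \cite{ces}. Koll\'ar raised the problem for rational singularities; see \cite{berquist} and \cite[Section 3]{ds}. Theorem \ref{thm--main} solves the problem for rational Gorenstein singularities. We do not treat arbitrary rational singularities.

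The closest earlier results come from the minimal model program (MMP). Canonical modifications exist by \cite{bchm} (see \cite[Section 1.4]{kollar-mmp}), and log canonical modifications of $\Q$-Gorenstein pairs exist by \cite{ox} and \cite{fh}. These models give no control of the index. For example, a non-Gorenstein canonical singularity is its own canonical modification. A resolution removes the non-Gorenstein points, but it also changes the singularities that we wish to keep. The difficulty therefore lies at the non-Gorenstein points in the closure of ${\rm Sing}\,U$. In dimension three, Hayakawa \cite{hayakawa} constructed explicit Gorenstein partial resolutions of terminal singularities, which are isolated. We know of no earlier result that controls the index for non-isolated singularities in all dimensions.

For families the situation is similar. The weakly semistable models of Abramovich and Karu \cite{ak} and the semistable models of Adiprasito, Liu and Temkin \cite{alt} have Gorenstein fibers, but their generic fibers are toroidal or smooth. Stable reduction (\cite{hx}, \cite{kollar-fam}) keeps a singular generic fiber, but it can raise the index, already for limits of smooth surfaces \cite{ksb}. Theorem \ref{thm--reduction} keeps both the generic fiber and the index.

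The proof of Theorem \ref{thm--main} has two parts. First, we extend $K_U$ to a $\Q$-divisor $M$ such that $rM$ is Cartier. On a log resolution, the log canonical divisor has the form $M+P-N$, and we make $P$ and $N$ disjoint. We then contract $P$ without changing a neighborhood of $N$. The resulting log canonical divisor has index dividing $r$ everywhere: near $N$ the variety is smooth, and away from $N$ the divisor is $M$. This proves Theorem \ref{thm--dlt}. Second, one crepant blow-up makes $r$ times the boundary Cartier, so that the boundary can be dropped.

The paper is organized as follows. Section \ref{sec2} contains definitions and the results that we quote. In Section \ref{sec3}, we construct the contraction of $P$. In Section \ref{sec4}, we prove the three theorems above. In Section \ref{sec5}, we discuss terminal singularities, mild morphisms, and the example \eqref{eq--example}.

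\section{Definitions and known results}\label{sec2}

A \emph{variety} is an integral separated scheme of finite type over $\mathbb{C}$. Canonical divisors on birational varieties are always defined by the same rational form.

\begin{defn}[Singularities of pairs, {\cite{km}, \cite{kollar-mmp}}]
A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ and an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier. For a prime divisor $E$ over $X$, we denote the log discrepancy by $A_{X,\Delta}(E)=a(E,X,\Delta)+1$. The pair is \emph{lc} (resp.~\emph{klt}) if $A_{X,\Delta}(E)\geq 0$ (resp.~$>0$) for all $E$. An \emph{lc place} of an lc pair is a divisor $E$ with $A_{X,\Delta}(E)=0$, and its center on $X$ is an \emph{lc center}. An lc pair is \emph{dlt} if it is simple normal crossing (\emph{snc}) at the generic point of every lc center.
\end{defn}

Every log resolution $\pi\colon W\to X$ of a normal variety will be chosen so that there is an effective $\pi$-exceptional divisor $G$ with $-G$ ample over $X$ (see \cite{kw}).

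\begin{defn}[Admissible morphism]\label{defn--adm}
Let $U$ be a non-empty normal open subset of a variety $X$. A morphism $X'\to X$ is \emph{$U$-admissible} if it is a finite composition of normalizations and blow-ups of coherent ideal sheaves that are trivial on $U$. Such a morphism is projective and is an isomorphism over $U$. We identify $U$ with its inverse image.
\end{defn}

\begin{rem}\label{rem--extend}
If $V\subset X$ is a non-empty open subset, then every $(U\cap V)$-admissible morphism $V'\to V$ is the restriction of a $U$-admissible morphism $X'\to X$. Indeed, normalization commutes with restriction to open subsets, and a coherent ideal sheaf on $V$ that is trivial on $U\cap V$ extends first to $U\cup V$ and then to $X$.
\end{rem}

\begin{lem}\label{lem--cartier}
Let $U\subset X$ be as in Definition \ref{defn--adm}, and let $L$ be a Cartier divisor on $U$. Then there is a $U$-admissible morphism $X_0\to X$ such that $X_0$ is normal, $X_0\setminus U$ is the support of an effective Cartier divisor, and $L$ extends to a Cartier divisor on $X_0$.
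\end{lem}

\begin{proof}
We may assume that $X$ is normal. Let $\bar L$ be the closure of $L$ and put $\mathcal{F}=\cO_X(\bar L)$. The first Fitting ideal of $\mathcal{F}$ is trivial on $U$. On its blow-up, the fractional ideal generated by $\mathcal{F}$ is invertible \cite[I.5.4]{rg}. We then blow up the complement of $U$ and normalize.
\end{proof}

We need the MMP only in the following form. It follows from \cite[Corollaries 1.4.2 and 3.9.2]{bchm}, because every divisor is big with respect to a birational morphism.

\begin{thm}\label{thm--bchm}
Let $W\to X$ be a projective birational morphism to a normal affine variety, and let $(W,\Xi)$ be a $\Q$-factorial klt pair. Then some $(K_W+\Xi)$-MMP over $X$ terminates with a $\Q$-factorial klt pair whose log canonical divisor is semi-ample.
\end{thm}

The rest of this section is used only for families.

\begin{defn}[Locally stable morphism, {\cite{kollar-fam}}]\label{defn--locst}
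Let $(Y,\Gamma)$ be a pair and let $S$ be a smooth variety. A morphism $g\colon (Y,\Gamma)\to S$ is \emph{locally stable} if it is flat, $\Supp\Gamma$ contains no generic point and no codimension one singular point of a fiber, and every closed fiber $(Y_s,\Gamma|_{Y_s})$ is semi-log canonical.
\end{defn}

\begin{thm}[{\cite[Theorem 4.54 and Corollary 4.55]{kollar-fam}}]\label{thm--criterion}
Let $g\colon (Y,\Gamma)\to S$ be a dominant morphism from a pair to a smooth variety of dimension $d$. Let $D_1+\cdots+D_d$ be an snc divisor whose components all pass through a closed point $s$. Then $g$ is locally stable near $Y_s$ if and only if $(Y,\Gamma+g^*(D_1+\cdots+D_d))$ is lc near $Y_s$.
\end{thm}

For toroidal embeddings and their cone complexes we follow \cite[Section 1]{ak}. All of them are strict. A divisor or a ray is \emph{horizontal} if the corresponding divisor dominates the base, and \emph{vertical} otherwise.

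\begin{thm}\label{thm--toroidal}
Let $W_0\to S$ be a projective surjective morphism of varieties, and let $Z\subsetneq W_0$ be a closed subset.
\begin{enumerate}
\item\label{tor-1} \emph{(\cite[Theorem 1.1]{adk})} There are projective birational morphisms $W_1\to W_0$ and $S_1\to S$ from smooth quasi-projective varieties and an induced toroidal morphism $h_1\colon (W_1,T_1)\to (S_1,\Sigma_1)$ of snc pairs such that $W_1\setminus T_1$ maps isomorphically onto an open subset of $W_0\setminus Z$.
\item\label{tor-2} \emph{(\cite[Section 4]{ak})} The cone complex of $(S_1,\Sigma_1)$ has a projective regular subdivision $\{\tau\}$ such that the cones $\sigma\cap h_1^{-1}(\tau)$, where $\sigma$ runs over the cones of $(W_1,T_1)$, form a projective subdivision in which every ray maps to a ray of $\{\tau\}$ or to zero. Any surjective toroidal morphism to a smooth base with this property on rays is equidimensional.
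\end{enumerate}
\end{thm}

\begin{rem}\label{rem--toroidal}
Let $h\colon (W,T)\to (S,\Sigma)$ be toroidal with $S$ smooth, and let $R$ be a divisor on an open subset of $S$ such that $\Sigma+R$ is reduced and snc. Then $(W,T+h^*R)$ is toroidal, hence lc, over this open subset. Indeed, let $S\to\mathbb{A}^k$ be given locally by equations of the components of $\Sigma$. By \cite[Theorem 3.5]{kato}, $W$ is \'etale locally smooth over $S\times_{\mathbb{A}^k}V$ for a toric morphism $V\to\mathbb{A}^k$. The equations of $R$ are part of a system of coordinates on the fibers of $S\to\mathbb{A}^k$.
\end{rem}

\begin{thm}[Kawamata's covering, {\cite[Theorem 17]{kawamata}, \cite[Section 5]{ak}}]\label{thm--cover}
Let $\Sigma$ be an snc divisor on a smooth quasi-projective variety $S$, and let $m$ be a positive integer. Then there are a reduced snc divisor $\Sigma+R$ and a finite surjective morphism $\tau\colon S'\to S$ from a smooth variety such that $\tau$ is \'etale outside $\Sigma+R$ and all its ramification indices over components of $\Sigma$ are divisible by $m$.
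\end{thm}

Let $x_1,\dots,x_d$ be local coordinates on $S$ that include equations of the components of $\Sigma+R$. By Abhyankar's lemma and the smoothness of $S'$, the morphism $\tau$ is analytically locally given by $x_i=(x_i')^{m_i}$, where $m_i=1$ for the coordinates that do not define components of $\Sigma+R$.

\section{Log MMP away from the non-lc locus}\label{sec3}

The lemma below is a variant of Hacon's dlt blow-up (see \cite[Section 10]{fujino}). The additional point is that a neighborhood of $N$ is left unchanged. To achieve this, we run an MMP for $(W,\Theta+N)$, which is usually not lc. A general theory of the MMP for pairs whose non-nef locus avoids the non-lc locus is due to Hashizume \cite{hashizume}. For the case that we need, we give a direct proof from Theorem \ref{thm--bchm}.

\begin{lem}\label{lem--contract}
Let $\pi\colon W\to X$ be a projective birational morphism of normal varieties such that $W$ is $\Q$-factorial and klt. Let $(W,\Theta)$ be an lc pair, and suppose that
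\begin{equation}\label{eq--PN}
K_W+\Theta=\pi^*M+P-N,
\end{equation}
where $M$ is a $\Q$-Cartier $\Q$-divisor on $X$, the $\Q$-divisors $P$ and $N$ are effective with disjoint supports, and $P$ is $\pi$-exceptional. Let $G$ be an effective Cartier divisor on $W$ such that $-G$ is $\pi$-ample. Put $W^\circ=W\setminus\Supp P$, and let $G^\circ$ be obtained from $G$ by deleting the components of $P$.

Then there is a birational morphism $f\colon Y\to X$ from a normal variety with the following properties, where $\Theta_Y$ is the birational transform of $\Theta$.
\begin{enumerate}[label=(\roman*)]
\item\label{con-i} $f$ is the blow-up of an ideal sheaf that is trivial outside $\pi(\Supp G^\circ)$.
\item\label{con-ii} The map $W\dashrightarrow Y$ embeds $W^\circ$ as an open subset whose complement has codimension at least two.
\item\label{con-iii} If $rM$ and $r(K_W+\Theta)$ are Cartier, then so is $r(K_Y+\Theta_Y)$.
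\item\label{con-iv} Every prime divisor $E$ over $X$ satisfies
\[
A_{Y,\Theta_Y}(E)=A_{W,\Theta}(E)+\ord_E P.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We put $\mathcal{R}=\bigoplus_{m\geq0}\mathcal{R}_m$, where $\mathcal{R}_m=\pi_*\cO_W(-mG^\circ)\subset\cO_X$. We will show that $\mathcal{R}$ is finitely generated and that $Y=\Proj_X\mathcal{R}$ is normal and satisfies \ref{con-ii}. Then \ref{con-i} also holds, since $Y$ is the blow-up of $\mathcal{R}_m$ for sufficiently divisible $m$.

These assertions are local on $X$, and they are unaffected if $G$ is replaced by a multiple. So we may assume that $X$ is affine, $M\sim_\Q0$, the divisor $H:=-G$ is very ample, and $H+N$ is ample. Fix a rational number $\delta>0$ such that every component of $P$ has positive coefficient in $P-\delta G$. For small rational $\epsilon>0$, the pair $(W,(1-\epsilon)\Theta)$ is klt and $\delta H+\epsilon\Theta$ is ample. Hence there is a klt pair $(W,\Xi)$ with $\Xi\sim_\Q\Theta+\delta H$. For $k\geq0$ we put
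\[
L_k=H+k(P+\delta H)=kP-(1+k\delta)G.
\]
By \eqref{eq--PN}, we have
\begin{equation}\label{eq--recursion}
K_W+\Xi+(L_k+N)\sim_\Q L_{k+1}.
\end{equation}

We construct birational contractions $W\dashrightarrow W_k$ over $X$ by induction on $k$, with the following properties. A subscript $W_k$ denotes the birational transform.
\begin{enumerate}[label=(\alph*)]
\item\label{ind-a} $W_k$ is projective over $X$, and $(W_k,\Xi_{W_k})$ is $\Q$-factorial and klt.
\item\label{ind-b} $W\dashrightarrow W_k$ restricts to an open embedding of $W^\circ$.
\item\label{ind-c} $(L_k)_{W_k}$ is semi-ample.
\end{enumerate}
We take $W_0=W$. Suppose that $W_k$ has been constructed. Since $\Supp N$ is contained in $W^\circ$ and is proper over $X$, its image in $W_k$ is closed. Thus $\Supp N_{W_k}\subset W^\circ$. By \ref{ind-c}, the stable base locus of $(L_k+N)_{W_k}$ is contained in $\Supp N_{W_k}$. On the other hand, $L_k+N$ is the sum of $kP$ and an ample divisor on $W$. Pushing forward effective divisors, we see that the same stable base locus is disjoint from $W^\circ$. It is therefore empty, so $(L_k+N)_{W_k}$ is semi-ample.

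Choose an effective $B\sim_\Q(L_k+N)_{W_k}$ such that $(W_k,\Xi_{W_k}+B)$ is klt. By \eqref{eq--recursion}, its log canonical divisor is $\Q$-linearly equivalent to $(L_{k+1})_{W_k}$. Let $W_k\dashrightarrow W_{k+1}$ be an MMP for this pair as in Theorem \ref{thm--bchm}. Then \ref{ind-a} and \ref{ind-c} hold for $k+1$. The exceptional locus of each extremal contraction is covered by curves on which the transform of $L_{k+1}$ is negative, so it lies in the stable base locus of that transform. Since $L_{k+1}$ is the sum of $(k+1)P$ and an ample divisor, this stable base locus avoids $W^\circ$ at each step. Hence \ref{ind-b} holds for $k+1$.

Now take $k$ so large that every component of $P$ has positive coefficient in $L_k$. Let $m$ be sufficiently divisible, and let $u$ be a rational function in $H^0(W_k,m(L_k)_{W_k})$. Then $u$ is regular on $W^\circ$. Since $P$ is exceptional and $X$ is normal, $u$ is regular on $X$. Thus a component of $P$ that is not contracted on $W_k$ would be a fixed component of $|m(L_k)_{W_k}|$. By \ref{ind-c}, all components of $P$ are contracted. It follows that $W_k\setminus W^\circ$ has codimension at least two and
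\[
H^0(W_k,m(L_k)_{W_k})=H^0(W^\circ,-m(1+k\delta)G)=H^0(X,\mathcal{R}_{m(1+k\delta)}).
\]
Therefore $\mathcal{R}$ is finitely generated, $Y$ is normal, and $(L_k)_{W_k}$ defines a birational morphism $W_k\to Y$. This morphism is injective on $W^\circ$, because $\mathcal{R}_m$ contains $\pi_*\cO_W(mH)$. Zariski's main theorem now gives \ref{con-ii}.

We return to the original $X$ and $M$. Let $N_Y$ be the transform of $N$. As before, $\Supp N_Y\subset W^\circ$. By \ref{con-ii} and \eqref{eq--PN}, we have
\[
K_Y+\Theta_Y=f^*M-N_Y.
\]
This divisor equals $K_W+\Theta$ on $W^\circ$ and equals $f^*M$ on $Y\setminus\Supp N_Y$. These two open subsets cover $Y$, so \ref{con-iii} holds.

Finally, the center of a divisor $E$ on $W$ meets $W^\circ$ if and only if its center on $Y$ does. Whether or not it does, we get $\ord_EN=\ord_EN_Y$. Hence $K_Y+\Theta_Y$ and $\pi^*M-N=K_W+\Theta-P$ have the same pullback to a common resolution. This is \ref{con-iv}.
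\end{proof}

\section{Proofs of main results}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm--dlt}]
We prove the theorem with the additional property that $f$ is $U$-admissible.

We apply Lemma \ref{lem--cartier} to $r(K_U+\Delta)$. We get a $U$-admissible morphism $X_0\to X$, an effective Cartier divisor $Z$ with support $X_0\setminus U$, and a Cartier divisor $L$ extending $r(K_U+\Delta)$. Put
\[
M=\tfrac1rL+cZ\quad\text{and}\quad B=M-K_{X_0},
\]
where the integer $c$ is so large that every component of $Z$ has coefficient at least one in $B$. Then $rM$ is Cartier and $B|_U=\Delta$.

Let $\pi\colon W\to X_0$ be a log resolution of $(X_0,B)$. Let $T$ be the reduced divisor with support $\Exc(\pi)\cup\pi^{-1}(\Supp Z)$, and put $\Theta=\Delta_W+T$, where $\Delta_W$ is the birational transform of $\Delta$. We write
\[
K_W+\Theta=\pi^*M+P-N,
\]
where $P=\sum p_iP_i$ and $N=\sum n_jN_j$ have positive coefficients and no common components. These divisors are supported on $T$, and the coefficient of a component $E$ of $T$ in $P-N$ is $A_{X_0,B}(E)\in\frac1r\mathbb{Z}$.

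We separate $P$ from $N$ by blowing up strata of codimension two, as in the principalization of monomial ideals (\emph{cf.}~\cite{goward}). Among the pairs $(i,j)$ with $P_i\cap N_j\neq\emptyset$, choose one for which $p_i+n_j$ is maximal, and blow up $P_i\cap N_j$. The result is again a log resolution of the required kind, the transforms of $P_i$ and $N_j$ are disjoint, and the new exceptional components have coefficient $p_i-n_j$. Suppose that this coefficient is positive and that a new component meets the transform of $N_l$. Then $P_i$ meets $N_l$, and
\[
(p_i-n_j)+n_l<p_i+n_l\leq p_i+n_j.
\]
The case of a negative coefficient is symmetric. Thus one pair with maximal sum disappears, and all new pairs have smaller sums. The sums are positive elements of $\frac1r\mathbb{Z}$, so the process terminates. We may therefore assume that $P$ and $N$ have disjoint supports.

By the choice of $c$, the divisor $P$ is $\pi$-exceptional. Since $(U,\Delta)$ is klt, every $\pi$-exceptional prime divisor whose image meets $U$ is a component of $P$. Let $G$ be an effective $\pi$-exceptional divisor with $-G$ ample over $X_0$, and let $Y\to X_0$ be given by Lemma \ref{lem--contract}. Then $\pi(\Supp G^\circ)$ is disjoint from $U$, so $Y\to X$ is $U$-admissible. The set $D=Y\setminus U$ is the support of the pullback of $Z$, and $\Theta_Y=\Delta_Y+D$ by Lemma \ref{lem--contract} \ref{con-ii}. By Lemma \ref{lem--contract} \ref{con-iii}, the divisor $r(K_Y+\Delta_Y+D)$ is Cartier. By Lemma \ref{lem--contract} \ref{con-iv}, the pair $(Y,\Delta_Y+D)$ is lc and each of its lc centers meets $W^\circ$, where the pair is snc. Hence it is dlt.
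\end{proof}

The next lemma removes the boundary. For $r=1$, it is modeled on the classical fact that an anticanonical divisor on a Cohen--Macaulay variety is Gorenstein \cite[Proposition 3.3.18]{bh}, applied to a $\mathbb{P}^1$-bundle over $Y$.

\begin{lem}\label{lem--pencil}
Let $(Y,D)$ be a quasi-projective dlt pair such that $D$ is reduced, $D$ is the support of an effective Cartier divisor, and $r(K_Y+D)$ is Cartier. Then there is a $(Y\setminus D)$-admissible morphism $\mu\colon Y'\to Y$ such that $Y'$ is $r$-Gorenstein klt.
\end{lem}

\begin{proof}
The pair has finitely many lc centers. They lie in $D$, and $Y$ is smooth at their generic points. Let $L$ be a Cartier divisor such that $\cO_Y(L-K_Y)$ is globally generated, and let $H\in|L-K_Y|$ be a general member. Then $H$ contains no lc center of $(Y,D)$. In particular, it has no common component with $D$. Since $K_Y+H$ is Cartier, so is $r(D-H)$.

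Choose a Cartier divisor $Z\geq rD$ with support $D$, and put $Z'=Z-r(D-H)$. This is an effective Cartier divisor. Let $\mu\colon Y'\to Y$ be the normalized blow-up of
\[
\mathcal{I}=\cO_Y(-Z)+\cO_Y(-Z').
\]
It is $(Y\setminus D)$-admissible. We write
\[
\mathcal{I}\cO_{Y'}=\cO_{Y'}(-F),\qquad \mu^*Z=F+rD',\qquad \mu^*Z'=F+rH'.
\]
Then $rD'$ and $rH'$ are effective Cartier divisors with disjoint supports, and $D'-H'=\mu^*(D-H)$. In particular, $\mu_*D'=D$. We claim that
\begin{equation}\label{eq--crepant}
K_{Y'}+D'=\mu^*(K_Y+D).
\end{equation}

The lemma follows from this equality. Indeed, it shows that $rK_{Y'}$ is Cartier and that
\[
A_{Y',0}(E)=A_{Y,D}(E)+\ord_ED'
\]
for every prime divisor $E$ over $Y$. If $A_{Y,D}(E)=0$, then the center of $E$ on $Y$ lies in $D$ and not in $H$. In this case $\ord_ED'\geq\ord_E(D-H)>0$. Thus $Y'$ is klt.

It remains to check \eqref{eq--crepant} along each $\mu$-exceptional prime divisor $E$. Let $y$ be the generic point of $\mu(E)$. Since $\mathcal{I}$ is invertible outside $D\cap H$, we have $y\in D\cap H$. Shrinking $Y$ around $y$, we write $r(D-H)=\dv\psi$. Then $Y'$ is finite over the closure of the graph of $\psi$ in $Y\times\mathbb{P}^1$. For dimension reasons, $y$ has codimension two and $E$ maps onto $\mu(E)\times\mathbb{P}^1$. Hence $\ord_E\psi=0$, and $\psi|_E$ is transcendental over the residue field of $y$. Since $D'$ and $H'$ are disjoint, we get $\ord_ED'=0$. So we have to prove that $A_{Y,D}(E)=1$.

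Let $\varphi$ be an $r$-th root of $\psi$, and let $\rho\colon\tilde Y\to Y$ be the normalization in the field $\mathbb{C}(Y)(\varphi)$. Let $\tilde E$ be a divisor over $\tilde Y$ lying above $E$, and let $\tilde y$ be the generic point of its center. Put $\tilde D=\rho^*D$ and $\tilde H=\rho^*H$. The morphism $\rho$ is \'etale in codimension one because $\dv\psi$ is divisible by $r$. The field extension is also unramified along $E$ because $\ord_E\psi=0$. By the ramification formula for log discrepancies \cite[Proof of Proposition 5.20]{km}, we have
\[
A_{\tilde Y,\tilde D}(\tilde E)=A_{Y,D}(E).
\]
Since $y\in H$, the closure of $y$ is not an lc center. So the same formula shows that every divisor centered at $\tilde y$ has positive log discrepancy with respect to $(\tilde Y,\tilde D)$. Moreover,
\[
K_{\tilde Y}+\tilde D=\rho^*(K_Y+H)+\dv\varphi
\]
is Cartier. Hence these log discrepancies are at least one.

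It follows that $\tilde Y$ and $\tilde D$ are regular at $\tilde y$. To see this, let $\sigma\colon V\to\Spec\cO_{\tilde Y,\tilde y}$ be the minimal resolution. The divisor
\[
K_V+\sigma_*^{-1}\tilde D-\sigma^*(K_{\tilde Y}+\tilde D)
\]
is effective, exceptional and $\sigma$-nef, so it is zero. As $K_V$ is $\sigma$-nef, $\sigma_*^{-1}\tilde D$ meets no exceptional curve. Since $\tilde y\in\tilde D$, this forces $\sigma$ to be an isomorphism. Blowing up $\tilde y$ then gives $2-{\rm mult}_{\tilde y}\tilde D\geq1$.

Choose regular parameters $x,z$ at $\tilde y$ with $\tilde D=(x=0)$. Then $\varphi=x/h$, where $h$ is an equation of $\tilde H$. Since $h$ is a non-unit that is not divisible by $x$, we have $(x,h)=(x,z^b)$ for some $b\geq1$. The function $\varphi|_{\tilde E}$ is transcendental over the residue field of $\tilde y$, so $\tilde E$ is an exceptional divisor of the normalized blow-up of $(x,z^b)$. This is the weighted blow-up with weights $(b,1)$. Therefore
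\[
A_{\tilde Y,\tilde D}(\tilde E)=(b+1)-b=1,
\]
which proves \eqref{eq--crepant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main}]
If $X$ is quasi-projective, we apply Theorem \ref{thm--dlt} with $\Delta=0$ and then Lemma \ref{lem--pencil}. The composition is $U$-admissible and has the required properties.

In general, we cover $X$ by non-empty affine open subsets $V_1,\dots,V_m$. We construct $U$-admissible morphisms $X_j\to X$ and $r$-Gorenstein klt open subsets $U_j\subset X_j$ that contain $U$ and the inverse images of $V_1,\dots,V_j$. We start with $X_0=X$ and $U_0=U$. Given $X_j$, the inverse image $V\subset X_j$ of $V_{j+1}$ is quasi-projective. By the first case, there is a $(V\cap U_j)$-admissible morphism $V'\to V$ such that $V'$ is $r$-Gorenstein klt. We extend it to a $U_j$-admissible morphism $X_{j+1}\to X_j$ by Remark \ref{rem--extend}, and we put $U_{j+1}=U_j\cup V'$. Then $Y=X_m$ is the desired model.

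For the last assertion, we take $X$ to be a Nagata compactification of the given variety, or a projective closure in the quasi-projective case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--reduction}]
The pair $(X_\eta,\Delta_\eta)$ extends to a klt pair $(U,\Delta)$ over a dense open subset of $S$, such that $\Delta$ is horizontal and $r(K_U+\Delta)$ is Cartier. By Lemma \ref{lem--cartier}, there are a $U$-admissible morphism $X_0\to X$ with $X_0$ normal and a $\Q$-divisor $M_0$ on $X_0$ such that $rM_0$ is Cartier and $M_0|_U=K_U+\Delta$.

\smallskip
\noindent\emph{Step 1. A toroidal model.}
Let $W_0\to X_0$ be a log resolution. Choose a smooth dense open subset of $U\setminus\Supp\Delta$ over which it is an isomorphism, and let $Z\subset W_0$ be the complement. Let $h_1\colon(W_1,T_1)\to(S_1,\Sigma_1)$ be given by Theorem \ref{thm--toroidal} (\ref{tor-1}), and let $\pi_1\colon W_1\to X_0$ be the induced morphism. The vertical components of $T_1$ are exactly the components of $h_1^{-1}(\Sigma_1)$. Let $\Theta_1$ be the sum of these components, the horizontal $\pi_1$-exceptional prime divisors, and the birational transform of $\Delta$. Then $\Theta_1\leq T_1$. For an integer $c\gg0$, put
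\[
Q=K_{W_1}+\Theta_1-\pi_1^*M_0-c\,h_1^*\Sigma_1.
\]
This divisor is supported on $T_1$, so its coefficients define a function $q$ on the cone complex that is linear on each cone. The function $q$ is positive on the horizontal exceptional rays, zero on the other horizontal rays, and negative on the vertical rays.

We now make three projective subdivisions.

First, we take the subdivisions of Theorem \ref{thm--toroidal} (\ref{tor-2}), and we denote the new base by $(S_2,\Sigma)$. Every cone of $W_1$ is a product $\sigma^h\times\sigma^v$ of the faces spanned by its horizontal and vertical rays, and $\sigma^h$ maps to zero. So only the factors $\sigma^v$ are subdivided, and $q$ is negative on all the new rays.

Second, we cut every cone along the hyperplane $q=0$. This subdivision is defined by the convex function $\max\{q,0\}$. Each new ray lies in a two-dimensional cone spanned by a ray with $q>0$ and a ray with $q<0$. The former is horizontal, so the new ray has the same image in the base as the latter.

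Third, we make the complex simplicial by star subdivisions along its rays. This adds no rays.

We obtain a toroidal morphism $h\colon(W,T)\to(S_2,\Sigma)$ such that $W$ is $\Q$-factorial and klt. Every ray maps to a ray or to zero, so $h$ is equidimensional. Over $S_2\setminus\Sigma$, the morphism $W\to W_1$ is an isomorphism. All new rays lie in cones spanned by components of $\lfloor\Theta_1\rfloor$, so they are lc places of $(W_1,\Theta_1)$. Define $\Theta$ by letting $K_W+\Theta$ be the pullback of $K_{W_1}+\Theta_1$. Then $0\leq\Theta\leq T$, the vertical part of $\Theta$ is $(h^*\Sigma)_{\rm red}$, and $r(K_W+\Theta)$ is Cartier.

\smallskip
\noindent\emph{Step 2. Restoring the generic fiber.}
Let $X_2$ be the normalization of the main component of $X_0\times_SS_2$, and let $\pi\colon W\to X_2$ be the induced morphism. Let $M$ be the sum of the pullbacks of $M_0$ and $c\Sigma_1$ to $X_2$. Then $rM$ is Cartier and
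\[
K_W+\Theta=\pi^*M+P-N,
\]
where $P$ and $N$ are the positive and negative parts of the pullback of $Q$. Their supports are disjoint, because $q$ does not change sign on any cone of $W$. The components of $P$ are exactly the horizontal $\pi$-exceptional divisors.

Since $W\to W_0$ is projective and birational and $W_0$ is smooth, there is an effective Cartier divisor $G$ on $W$ that is exceptional over $X_0$ and such that $-G$ is ample over $X_0$. Then $-G$ is also ample over $X_2$. Let $Y_2\to X_2$ be given by Lemma \ref{lem--contract}, and let $g_2\colon Y_2\to S_2$ be the induced morphism. The divisor $G^\circ$ is vertical, so the generic fiber of $g_2$ is $X_\eta$. The transform of $\Theta$ is
\[
\Theta_2=\Gamma_2+(g_2^*\Sigma)_{\rm red},
\]
where $\Gamma_2$ is the closure of $\Delta_\eta$. Lemma \ref{lem--contract} gives the following properties.
\begin{enumerate}[label=(\alph*)]
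\item\label{red-a} $r(K_{Y_2}+\Theta_2)$ is Cartier.
\item\label{red-b} Every vertical prime divisor on $Y_2$ maps onto a divisor of $S_2$, since the same holds on $W$.
\item\label{red-c} If $\Sigma+R$ is a reduced snc divisor on an open subset of $S_2$, then $(Y_2,\Theta_2+g_2^*R)$ is lc over this subset. Here we use Remark \ref{rem--toroidal}.
\item\label{red-d} $(Y_2,\Theta_2)$ is klt over $S_2\setminus\Sigma$, since there $(W,\Theta)$ is snc and $\lfloor\Theta\rfloor=\Supp P$.
\end{enumerate}

\smallskip
\noindent\emph{Step 3. Finite base change.}
Let $m$ be a common multiple of the coefficients of $g_2^*\Sigma$. Take $\tau\colon S'\to S_2$ and $R$ as in Theorem \ref{thm--cover}, and put $\Sigma'=(\tau^*(\Sigma+R))_{\rm red}$. Since $\tau$ is flat and $X_\eta$ is geometrically integral, $Y_2\times_{S_2}S'$ is integral. Let $Y$ be its normalization, with projections $\rho\colon Y\to Y_2$ and $g\colon Y\to S'$, and put $\Gamma=\rho^*\Gamma_2$. Then (i) holds.

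By \ref{red-c}, the divisor $g_2^*R$ is reduced and has no common component with $\Theta_2$. By \ref{red-b}, the choice of $m$, and Abhyankar's lemma, $g^*\Sigma'$ is reduced. The morphism $\rho$ is \'etale outside this divisor, so the ramification formula reads
\begin{equation}\label{eq--hurwitz}
K_Y+\Gamma+g^*\Sigma'=\rho^*(K_{Y_2}+\Theta_2+g_2^*R).
\end{equation}
Together with \ref{red-a}, this proves (iii). By \ref{red-c} and \ref{red-d}, the pair $(Y,\Gamma+g^*\Sigma')$ is lc and is klt outside $g^{-1}(\Sigma')$. Hence $(Y,\Gamma)$ is klt.

Let $s'\in S'$ be a closed point. Near $\tau(s')$, choose $R_1$ such that $\Sigma+R+R_1$ is a reduced snc divisor with $\dim S$ components through $\tau(s')$. By the local form of $\tau$, the divisor $\Sigma'+\tau^*R_1$ is reduced and snc near $s'$, with $\dim S$ components through $s'$. By \ref{red-c} and \eqref{eq--hurwitz}, the pair $(Y,\Gamma+g^*(\Sigma'+\tau^*R_1))$ is lc near $Y_{s'}$. Theorem \ref{thm--criterion} gives (ii).

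If $r=1$, then $\Gamma=0$, and $Y$ is Gorenstein because klt singularities are Cohen--Macaulay. As $g$ is flat and $S'$ is smooth, the fibers are Gorenstein.
\end{proof}

\section{Further properties and a log canonical example}\label{sec5}

We first record two refinements for $r=1$. We do not know whether the first one holds for terminal singularities of higher index.

\begin{thm}\label{thm--terminal}
In Theorem \ref{thm--main}, suppose that $r=1$ and that $U$ is terminal. Then $Y$ can be chosen Gorenstein and terminal.
\end{thm}

\begin{proof}
Let $Y_0\to X$ be given by Theorem \ref{thm--main}, and let $\pi\colon W\to Y_0$ be a log resolution. Since $Y_0$ is canonical, $K_W=\pi^*K_{Y_0}+P$ with $P$ effective. We apply Lemma \ref{lem--contract} with $\Theta=N=0$ and with $G$ exceptional. Every exceptional divisor whose image meets $U$ is a component of $P$, so the resulting morphism $Y\to Y_0$ is an isomorphism over $U$. The divisor $K_Y$ is Cartier. A divisor $E$ that is exceptional over $Y$ is either exceptional over $W$ or a component of $P$. In both cases $A_{Y,0}(E)=A_{W,0}(E)+\ord_EP>1$.
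\end{proof}

Following Abramovich and Karu \cite{ak}, we call a flat morphism $Y\to S'$ \emph{mild} if $Y\times_{S'}B$ has rational Gorenstein singularities for every dominant morphism $B\to S'$ from a variety with rational Gorenstein singularities. The generic fiber of a mild morphism has rational Gorenstein singularities. This necessary condition is also sufficient for a mild reduction that keeps the generic fiber.

\begin{thm}\label{thm--mild}
If $r=1$, then the morphism $Y\to S'$ in Theorem \ref{thm--reduction} is mild.
\end{thm}

\begin{proof}
Let $B\to S'$ be as above, and let $\beta\colon\tilde B\to B$ be a resolution. The base changes $Y_B$ and $Y_{\tilde B}$ are Gorenstein. They are flat over normal bases, with reduced fibers and normal generic fibers, so they are normal. By Theorem \ref{thm--criterion}, $Y_{\tilde B}$ is lc, and it remains lc after adding the pullback of any locally defined smooth divisor on $\tilde B$. Hence any lc center would dominate $\tilde B$. Since the generic fiber is klt, $Y_{\tilde B}$ is klt. Finally, the relative canonical divisor of $Y_{\tilde B}\to Y_B$ is the pullback of $K_{\tilde B}-\beta^*K_B$, which is effective. Thus $Y_B$ is klt.
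\end{proof}

We close with the example announced in Remark \ref{rem--lc}. Its singular locus is a curve of cones over a K3 surface, and the obstruction comes from the monodromy along this curve.

\begin{thm}\label{thm--lc}
The fourfold $U$ in \eqref{eq--example} is Gorenstein and lc. There is no lc pair $(Y,B)$ such that $Y$ is a complete variety containing $U$ as an open subset, $B|_U=0$, and $K_Y+B$ is Cartier.
\end{thm}

\begin{proof}
The plane sextic $x^5y+y^5z+z^5x=0$ is smooth. Hence
\[
V=\{w^2=x^5y+y^5z+z^5x\}\subset\mathbb{P}(1,1,1,3)
\]
is a smooth K3 surface. Let $C\subset\mathbb{A}^4$ be the affine cone over $V$. We let a primitive cube root of unity $\zeta$ act on $C\times\mathbb{A}^1_s$ and on $V\times\mathbb{A}^1_s$ by
\[
(x,y,z,w;s)\longmapsto(x,\zeta y,\zeta^2z,\zeta^2w;\zeta s).
\]
The fixed points on $V$ are the three points over the coordinate points of $\mathbb{P}^2$. Local coordinates at these points are
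\[
(z/x,\,w/x^3),\qquad (x/y,\,w/y^3),\qquad (y/z,\,w/z^3),
\]
and all of them have weight $\zeta^2$. Therefore the threefold $T=(V\times\mathbb{A}^1)/\boldsymbol{\mu}_3$ has three singular points, each of type $\frac13(2,2,1)$. In particular, $T$ is terminal. The function $t=s^3$ defines a projective morphism $T\to\mathbb{A}^1$. Let $F$ be its reduced fiber over $0$. A nowhere vanishing $2$-form $\omega$ on $V$ has weight $\zeta^4=\zeta$. So $s\,\omega\wedge ds$ descends to a form $\theta_0$ on $T$, and $\dv\theta_0=F$.

The invariant functions $x$, $y/s$, $z/s^2$, $w/s^2$ and $t$ identify the free quotient $(C\times\mathbb{G}_m)/\boldsymbol{\mu}_3$ with $U$. The total space of $\cO_V(-1)$ resolves $C$, and this gives a resolution $\nu\colon\tilde U\to U$ with a single smooth exceptional divisor $E\simeq T\setminus F$. Since $K_V\sim0$, we have $K_{\tilde U}+E=\nu^*K_U$. Hence the hypersurface $U$ is lc, and $E$ is its only lc place. The center of $E$ is the punctured $t$-axis $\ell\simeq\mathbb{G}_m$.

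Suppose that a pair $(Y,B)$ as in the statement exists. The normalization of the closure of $\ell$ in $Y$ is $\mathbb{P}^1_t$. We replace $Y$ by an affine neighborhood of the image of $0\in\mathbb{P}^1_t$ on which $\cO_Y(K_Y+B)$ has a generator, and we take a dlt blow-up of $(Y,B)$ \cite[Section 10]{fujino}. The center of $E$ on this model lies in a component $S$ of the reduced boundary. Then $S$ is an lc place whose center on $Y$ meets $U$, so $S$ is the birational transform of $E$. The variety $S$ is normal, and it is proper and surjective over a neighborhood of $0$ in $\mathbb{P}^1_t$.

By adjunction \cite[Section 4.1]{kollar-mmp}, the residue of the generator along $S$ is a rational $3$-form $\theta$ with $\dv_S\theta=-B_S$, where $B_S$ is effective and $(S,B_S)$ is lc. The residue can equally be computed on $E\subset\tilde U$, so $\theta$ has no zeros or poles on the generic fiber of $T\to\mathbb{A}^1$. Thus $\theta=u\theta_0$ for some non-zero $u\in\mathbb{C}(t)$. Put $k=\ord_0u$. Every prime divisor $E'$ over $T$ with $\ord_{E'}t>0$ also has a center on $S$, and
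\begin{equation}\label{eq--order}
a(E',S,B_S)=\ord_{E'}\theta=a(E',T,0)+(1+3k)\ord_{E'}F.
\end{equation}
Taking $E'=F$, we get $1+3k\geq-1$, so $k\geq0$. Since $T$ is terminal, the right hand side of \eqref{eq--order} is then positive for every such $E'$. But if $E'$ is a component of the fiber of $S$ over $0$, the left hand side is at most zero because $B_S$ is effective. This is a contradiction.
\end{proof}

Passing to the normalization with its conductor, we see that $U$ has no Gorenstein semi-log canonical compactification either.

\end{document}
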